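\documentclass{amsart}

\usepackage{amsmath,amsthm}
\usepackage{amssymb}
\usepackage[french,english]{babel}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Eymard's factorization problem]{Eymard's factorization problem and
failure of Beurling's index property in $\ell^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a locally compact group $G$, every function of the Fourier algebra is a
single coefficient of the regular representation. Eymard's problem asks
whether this is also true of the Fig\`a-Talamanca--Herz algebra $A_p(G)$
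for $p\neq2$. We prove that it is true if and only if $G$ is finite or
noncompact.

On noncompact groups, Riesz products with large gaps allow us to prescribe
a whole matrix of coefficients. It follows that the shift on $\ell^p$,
$1<p<2$, has invariant subspaces of every index. Abakumov and Borichev had
found such subspaces for $p>2$.

\medskip

\noindent{\bf Le probl\`eme de factorisation d'Eymard et l'indice des
sous-espaces invariants de $\ell^p$.}

\noindent{\bf R\'esum\'e.} Pour $p\neq2$, toute fonction de $A_p(G)$ est un
coefficient de la repr\'esentation r\'eguli\`ere dans $L^p(G)$ si et
seulement si $G$ est fini ou non compact. La m\^eme construction fournit,
pour $1<p<2$, des sous-espaces de $\ell^p$ invariants par le d\'ecalage et
d'indice arbitraire.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $u$ be the sequence of Fourier coefficients of an integrable function
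on the circle. That function is a product of two square integrable ones, so
$u$ is the convolution of two sequences in $\ell^2(\ZZ)$. In particular, an
absolutely convergent series of such convolutions can be rewritten as a
single one. Eymard \cite{E1} extended this fact to all locally compact
groups.

For other exponents Plancherel's theorem is no longer available. Let $G$ be
a locally compact group with a left Haar measure, let $1<p<\infty$ and
$1/p+1/q=1$. The \emph{coefficient} of $f\in L^p(G)$ and $g\in L^q(G)$ is
the function
$$
[f,g](x):=\int_G f(x^{-1}y)\,\overline{g(y)}\,dy .
$$
The algebra $A_p(G)$ of Fig\`a-Talamanca \cite{FT} and Herz \cite{H}
consists of the sums $u=\sum_n[f_n,g_n]$ with
$\sum_n\|f_n\|_p\|g_n\|_q<\infty$. Its norm $\|u\|$ is the infimum of these
quantities. We refer to \cite{D} for its role in the theory of convolution
operators. The next question goes back to Eymard's Bourbaki lecture
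\cite{E2}.

\begin{problem}[Eymard]\label{pb:eymard}
Let $p\neq2$. Is every $u\in A_p(G)$ of the form $[f,g]$, with
$f\in L^p(G)$ and $g\in L^q(G)$?
\end{problem}

We know of no earlier answer for an infinite group. We give the answer for
all groups in Theorem \ref{th:eymard}: it is positive exactly when $G$ is
finite or noncompact. In the noncompact case we solve infinite systems
$[f_i,g_j]=u_{ij}$, which cannot be done in $\ell^2(\ZZ)$ even for two by
two systems.

This has a consequence for the shift $z$ on $\ell^p(\NN)$, where
$\NN=\{0,1,\dots\}$. The \emph{index} of a closed invariant subspace $M$ is
the dimension of $M/zM$. By Beurling's theorem \cite{Be}, every nonzero $M$
has index $1$ when $p=2$. The same holds for $p=1$, while Abakumov and
Borichev \cite{AB} showed that all indices occur for $p>2$. To our
knowledge the remaining range has stayed open, see also \cite{CMR}.

\begin{problem}\label{pb:index}
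Let $1<p<2$. Does every nonzero closed invariant subspace of $\ell^p(\NN)$
have index $1$?
\end{problem}

Here one might expect a positive answer, since $\ell^p(\NN)$ is contained
in the Hardy space $H^2$. We show in Theorem \ref{th:index} that all
indices occur again.

Our starting point is the method by which Bonami and R\'ev\'esz
\cite{BR1,BR2} disproved Wiener's property for series with gaps. For $p=2$,
large gaps force a polynomial to be equidistributed. For other exponents,
Riesz products with large gaps give polynomials that concentrate, and these
can be added up with disjoint humps. We follow the same plan with the norm
of $A_p$ in place of an integral over a set. Riesz products with small
$\ell^q$ coefficients were also used by Lev and Olevskii \cite{LO} for
cyclic vectors in $\ell^p$. The final scheme of successive corrections, and
its link with the index, come from S.~Brown \cite{Br} and from Apostol,
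Bercovici, Foias and Pearcy \cite{ABFP}. The new point is that the
approximate orthogonality required by this scheme holds on every noncompact
group as soon as $p\neq2$.

\section{$L^2$ results and Riesz products with large gaps}\label{sec:riesz}

We have $[g,f](x)=\overline{[f,g](x^{-1})}$, so the roles of $p$ and $q$
can be exchanged. \emph{In all proofs we assume that $1<p<2<q$.} The letter
$f$ is used for functions in $L^p$, and $g$ for functions in $L^q$.

Let $\RR[G]$ be the algebra of finite formal sums
$\theta=\sum\theta(s)s$ with $s\in G$, and put
$\check\theta:=\sum\theta(s)s^{-1}$. We write $\|\theta\|_r$ for the
$\ell^r$ norm of the coefficients. If $\Delta$ is the modular function, the
formulas
$$
(sf)(y):=\Delta(s)^{1/p}f(ys),\qquad (sg)(y):=\Delta(s)^{1/q}g(ys)
$$
define strongly continuous isometric actions of $G$ on $L^p$ and $L^q$. We
extend them linearly to $\RR[G]$. Since $[sf,sg]=[f,g]$, we have
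\begin{equation}\label{eq:adjoint}
[\phi f,\psi g]=[f,\check\phi\psi g]\qquad(\phi,\psi\in\RR[G]).
\end{equation}
If $f$ vanishes outside $C$, then $sf$ vanishes outside $Cs^{-1}$. Note
that $Cs^{-1}$ and $Ct^{-1}$ are disjoint unless $s^{-1}t\in C^{-1}C$.

\begin{remark}\label{rem:two}
Take $G=\ZZ$ and $p=2$. Up to a reflection, the Fourier transform of
$[f,g]$ is $\hat f\,\overline{\hat g}$, and the norm of $A_2$ is the $L^1$
norm of this product. So the transforms of $[f_i,g_j]$ form a matrix of
rank at most one at almost every point. Moreover, if $\|f\|_2=\|g\|_2=1$
and $[f,g]$ is close to $\delta_0$ in $A_2$, then $|\hat g|$ is close to
$1$ in $L^2$. In particular $g$ cannot be small in $A_2$. Both facts will
fail for $p\neq2$.
\end{remark}

\begin{definition}
Elements $\gamma_1,\dots,\gamma_K$ of an abelian group $\Gamma$ are
\emph{lacunary} if no $\gamma_n$ is of the form
$\prod_{i<n}\gamma_i^{c_i}$ with integers $|c_i|\leq2$. We then expand the
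Riesz product into its homogeneous parts,
$$
\prod_{i=1}^K(1+\gamma_i)=\sum_{m=0}^KR_m,\qquad
R_m:=\sum_{\#S=m}\ \prod_{i\in S}\gamma_i .
$$
\end{definition}

Each $R_m$ has $\binom Km$ coefficients equal to $1$ and all the others
equal to $0$.

\begin{lemma}\label{l:riesz}
Fix $m\geq2$ and put $B:=K^{1/q}\binom{K-1}{m-1}$. Define $J$ by
$$
\check R_{m-1}R_m=\binom{K-1}{m-1}R_1+J .
$$
Then, as $K\to\infty$, uniformly over lacunary sequences,
\begin{equation}\label{eq:riesz}
\frac{\|\check R_1R_1-K\|_q}{K}\to0,\qquad
\frac{\|J\|_q}{B}\to0,\qquad
\frac{\|R_{m-1}\|_p\|R_m\|_q}{B}\to m^{-1/q}.
\end{equation}
\end{lemma}

\begin{proof}
An element of $\Gamma$ has at most $2^l$ representations
$\prod\gamma_i^{c_i}$ with $l$ exponents equal to $\pm1$ and the others
zero. Indeed, lacunarity determines the largest index that occurs, there
are two choices for its exponent, and we proceed by induction. With $l=2$
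this gives $\|\check R_1R_1-K\|_q=O(K^{2/q})$.

The product $\check R_{m-1}R_m$ is a sum over pairs $(S',S)$ of sets with
$m-1$ and $m$ elements. The pairs with $S'\subset S$ give the main term.
Consider those with $\#(S\cap S')=r\leq m-2$, and put $l:=2m-1-2r$. They
produce $O(K^l)$ elements of $\Gamma$, each of them $O(K^r)$ times. Their
sum has $\ell^q$ norm $O(K^{r+l/q})$. Since $q>2$, the exponent increases
with $r$. Hence $\|J\|_q=O(K^{m-2+3/q})=O(BK^{2/q-1})$.

Finally,
$\|R_{m-1}\|_p\|R_m\|_q=\binom K{m-1}\big(\frac{K-m+1}m\big)^{1/q}$.
\end{proof}

We identify $\RR[\ZZ]$ with the Laurent polynomials in $z$. Choosing
$\gamma_n=z^{4^n}$, we get the following statement.

\begin{theorem}\label{th:poly}
Let $1<p<2$ and $\e>0$. There exist real polynomials
$\Phi,\Psi,\Xi,\Theta$ such that $\Phi$ and $\Psi$ have their spectrum in
$\{4^n:n\geq1\}$, $\|\Phi\|_p=\|\Psi\|_q=1$, and
$$
\|\check\Phi\Psi-1\|_q\leq\e,\qquad
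\|\Psi-\check\Xi\Theta\|_q\leq\e,\qquad
\|\Xi\|_p\|\Theta\|_q\leq\e .
$$
\end{theorem}

\begin{proof}
Choose $m$ with $m^{-1/q}<\e$, and then $K$ large. Take
$\Phi:=K^{-1/p}R_1$, $\Psi:=K^{-1/q}R_1$, $\Xi:=R_{m-1}$ and
$\Theta:=R_m/B$.
\end{proof}

On $\ZZ$ the norm of $A_p$ is at most that of $\ell^q$. So $[\Phi,\Psi]$ is
within $\e$ of $\delta_0$ in $A_p(\ZZ)$, although $\Psi$ has norm at most
$2\e$ there. This is what Remark \ref{rem:two} excludes for $p=2$.

\section{Moving coefficients to infinity}\label{sec:moving}

The next theorem moves a pair of functions far away. Their coefficient is
almost unchanged, and the new functions almost do not interact with the old
ones.

\begin{theorem}\label{th:move}
Let $1<p<2$, let $G$ be noncompact, $C\subset G$ compact and $\e>0$. Let
$\FF\subset L^p(G)$ and $\GG\subset L^q(G)$ be finite sets of functions
vanishing outside $C$. Then there exist $\phi,\psi\in\RR[G]$ with the
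following properties. For $f\in\FF$ and $g\in\GG$, the functions $\phi f$
and $\psi g$ vanish on $C$, have the same norms as $f$ and $g$, and satisfy
\begin{equation}\label{eq:move}
\|[\phi f,\psi g]-[f,g]\|\leq\e,\qquad
\|[\phi f,g]\|\leq\e,\qquad
\|[f,\psi g]\|\leq\e .
\end{equation}
When $G=\ZZ$, we may require $\phi f$ and $\psi g$ to be supported in
$\NN$.
\end{theorem}

We first sort the noncompact groups into three classes. A group is called
ICC if all its nontrivial conjugacy classes are infinite.

\begin{lemma}\label{l:structure}
A noncompact locally compact group $G$ has at least one of the following
properties.
\begin{itemize}
\item[(a)] There are a closed subgroup $L$ and a compact open normal
subgroup $N$ of $L$ such that $\Gamma:=L/N$ is infinite and abelian.
\item[(b)] The same holds with $\Gamma$ infinite and ICC.
\item[(c)] Every neighborhood of the identity contains an element whose
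conjugacy class is not relatively compact.
\end{itemize}
\end{lemma}

\begin{proof}
A noncompact connected locally compact group contains a closed copy of
$\RR$, see \cite{MZ}. So (a) holds with $L\simeq\ZZ$ unless the identity
component of $G$ is compact. In that case van Dantzig's theorem provides a
compact open subgroup $U$.

Assume first that the indices $[U:U\cap bUb^{-1}]$ are unbounded. Choose
$b_n$ such that $U\cap b_nUb_n^{-1}$ has measure at most $2^{-n}$. For a
coset $cU$, the set $\{h\in U:b_n^{-1}hb_n\in cU\}$ is empty or is a left
coset of $U\cap b_nUb_n^{-1}$. The compact sets $b_n^{-1}Ub_n$ meet only
countably many cosets $cU$. By the Borel--Cantelli lemma,
$b_n^{-1}hb_n\to\infty$ for almost every $h\in U$. This gives (c).

If the indices are bounded, Schlichting's theorem \cite{S}, see also
\cite{BL}, states that $U$ is commensurable with a normal subgroup of $G$.
The closure $N$ of that subgroup is compact, open and normal, and $G/N$ is
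infinite. Let $\Gamma_0$ be the subgroup of the elements of $G/N$ with
finite conjugacy class. If $\Gamma_0$ is finite, then $(G/N)/\Gamma_0$ is
ICC, and (b) holds after enlarging $N$. If $\Gamma_0$ is infinite, the
centralizer in $\Gamma_0$ of any finite subset has finite index. By
induction we find infinitely many commuting elements, and (a) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:move}]
We may assume that $C$ is nonempty and that all $f\in\FF$ and $g\in\GG$
have norm at most $1$. It suffices to obtain \eqref{eq:move} with an
absolute multiple of $\e$. All terms $o(1)$ refer to $K\to\infty$.

In cases (a) and (b), write $\dot s$ for the class in $\Gamma$ of $s\in L$.
Let $D$ be the image in $\Gamma$ of $L\cap C^{-1}C$. It is finite and
symmetric, and contains the identity. For $\theta\in\RR[L]$, let
$|\theta|_q$ be the $\ell^q(\Gamma)$ norm of
$\gamma\mapsto\sum_{\dot s=\gamma}|\theta(s)|$. A point of $G$ belongs to
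sets $Cs^{-1}$ for at most $\#D$ classes $\dot s$. Therefore
\begin{equation}\label{eq:overlap}
\|\theta g\|_q\leq\#D\cdot|\theta|_q\qquad(g\in\GG).
\end{equation}

\medskip\noindent\emph{Case (a).}
We want to use Lemma \ref{l:riesz} in $\Gamma$, but we have to control the
commutators, which lie in $N$. We do this with the Galvin--Glazer argument.
For an ultrafilter $\omega$ on the set $L$ and $X\subset L$, put
$X^\star:=\{v\in X:Xv^{-1}\in\omega\}$. The ultrafilters that contain no
coset of $N$ form a nonempty compact subsemigroup of $\beta L$. By Ellis'
theorem one of them, $\omega$, is idempotent, see \cite{HS}. Then
$X\in\omega$ implies $X^\star\in\omega$. It also implies
$X^\star v^{-1}=(Xv^{-1})^\star\in\omega$ for all $v\in X^\star$.

Since $N$ is compact, we can define
$$
\kappa(v):=\lim_{b\to\omega}b^{-1}v^{-1}bv\in N,\qquad
c:=\lim_{v\to\omega}\kappa(v)\in N .
$$
Let $\Omega$ be the open set of those $s\in N$ for which
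$\|sg-cg\|_q<\e$ for all $g\in\GG$. Then
$X:=\{v:\kappa(v)\in\Omega\}$ belongs to $\omega$.

We choose $a_1,a_2,\dots\in X^\star$ inductively. For
$S=\{i_1<\dots<i_k\}$, put $w_S:=a_{i_k}\cdots a_{i_1}$. We require that
$$
a_nv\in X^\star\quad\text{and}\quad a_n^{-1}v^{-1}a_nv\in\Omega
$$
for all $v=w_S$ with $\emptyset\neq S\subset\{1,\dots,n-1\}$. We also
require that $\dot a_n\notin D\prod_{i<n}\dot a_i^{c_i}$ whenever all
$|c_i|\leq2$. These are finitely many conditions, and each of them defines
a set in $\omega$, so the choice is possible. The $\dot a_n$ are lacunary.
The sets $Cs^{-1}$ and $Ct^{-1}$ are disjoint for $s\in w_SN$,
$t\in w_{S'}N$ and $S\neq S'$.

Let $R_m$ now denote the sum in $\RR[L]$ of the $w_S$ with
$S\subset\{1,\dots,K\}$ and $\#S=m$. Put
$$
\phi:=K^{-1/p}R_1c,\qquad\psi:=K^{-1/q}R_1c .
$$
The assertions on norms and supports follow from disjointness. We have
$|\check\phi\psi-1|_q=o(1)$ by \eqref{eq:riesz}, and
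$|\check\phi|_q=K^{1/q-1/p}=o(1)$. By \eqref{eq:adjoint} and
\eqref{eq:overlap}, the first two inequalities of \eqref{eq:move} hold for
large $K$.

For the third one, fix $m\geq2$ with $m^{-1/q}<\e$. If $i\in S$, then
$w_{S\setminus\{i\}}^{-1}w_S=v^{-1}a_iv$, where $v=v_{S,i}$ is the ordered
product of the $a_j$ with $j\in S$ and $j<i$. Hence
$$
\check R_{m-1}R_m=\sum_{i=1}^K\sum_{S\ni i}v_{S,i}^{-1}\,a_i\,v_{S,i}+J,
\qquad |J|_q=o(B),
$$
by Lemma \ref{l:riesz}. The element $v_{S,i}^{-1}a_iv_{S,i}$ lies in
$a_i\Omega$ unless $i=\min S$. Let $\tau_i\in[0,1]$ be the proportion of
the sets $S\ni i$ for which $i=\min S$. Then $\sum_i\tau_i=K/m$. The mean
of $v_{S,i}^{-1}a_iv_{S,i}\,g$ over $S\ni i$ differs from $a_icg$ by at
most $\e+2\tau_i$ in norm. These differences have disjoint supports, so
$$
\|B^{-1}\check R_{m-1}R_mg-\psi g\|_q\leq\e+2m^{-1/q}+o(1).
$$
Using \eqref{eq:adjoint} and the last limit in \eqref{eq:riesz}, we get
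$$
\|[f,\psi g]\|\leq B^{-1}\|R_{m-1}f\|_p\|R_mg\|_q+3\e+o(1)\leq4\e+o(1).
$$
When $G=\ZZ$, no ultrafilter is needed. We take $N$ trivial and the $a_n$
negative and rapidly decreasing, which puts the supports in $\NN$.

\medskip\noindent\emph{Case (b).}
Let $\Phi,\Psi,\Xi,\Theta$ be given by Theorem \ref{th:poly}, and let $d$
bound their degrees. We will substitute sums of words for the powers of
$z$.

By Neumann's lemma \cite{N}, a group is not a finite union of cosets of
subgroups of infinite index. We apply it to centralizers and to the trivial
subgroup. For each finite $F\subset\Gamma$, it gives an element $b$ such
that
\begin{equation}\label{eq:free}
b\notin F,\qquad b^{-1}\gamma b\notin F\quad
\text{for all }\gamma\in F\setminus\{e\}.
\end{equation}
Choose \emph{letters} $a_1,\dots,a_K\in L$ such that $\dot a_n$ satisfies
\eqref{eq:free} with $F=F_n$. Here $F_n$ is the set of products of at most
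$2d+3$ elements of $D\cup\{\dot a_i^{\pm1}:i<n\}$. A \emph{word} is a
possibly empty product of at most $d$ distinct letters, in any order. We
need two facts. In their statements and proofs we compute in $\Gamma$ and
omit the dots.

\smallskip
(i) \emph{If $w,w'$ are words and $w'\in wD$, they are the same word.}

Let $w'=w\delta$ with $\delta\in D$. Let $b$ be the letter of highest index
in $w$ or $w'$. By \eqref{eq:free} it occurs in both, say $w=ubv$ and
$w'=u'bv'$. Then $b^{-1}(u^{-1}u')b=v\delta v'^{-1}$. By \eqref{eq:free}
again, $u'=u$ and $v'=v\delta$. We conclude by induction on the length.

\smallskip
(ii) \emph{An element of $\Gamma$ has at most $d+1$ representations
$a^{-1}w$, where $a$ is a letter and $w$ is a word not beginning with $a$.}

By (i), $a$ determines $w$. So it suffices to show that if
$a^{-1}w=a'^{-1}w'$ and $a$ has a higher index than $a'$, then $a$ occurs
in $w'$. Take a counterexample of minimal length. Let $b$ be the highest
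letter in $a,w,w'$. If $b\neq a$, then as before $w=ubv$, $w'=u'bv'$ and
$a^{-1}u=a'^{-1}u'$, which is a shorter counterexample. So $b=a$. By
\eqref{eq:free} this letter occurs in $w$, say $w=uav$. The word $u$ is
nonempty, so $u\neq e$ by (i). But $a^{-1}ua=a'^{-1}w'v^{-1}$, which
contradicts \eqref{eq:free}.

\smallskip
For $0\leq k\leq d$, let $\Sigma_k\in\RR[L]$ be the sum of the $n_k\sim K^k$
words of length $k$. Put $V_k:=n_k^{-1/p}\Sigma_k$ and
$W_k:=n_k^{-1/q}\Sigma_k$, with $W_k:=0$ for $k<0$. For a Laurent
polynomial $P=\sum P_kz^k$ of degree at most $d$, put
$W(P):=\sum P_kW_k$. For polynomials define $V(P)$ in the same way. By (i),
distinct words give translates with disjoint supports. Hence
\begin{equation}\label{eq:isom}
\|V(P)f\|_p=\|P\|_p\|f\|_p,\qquad\|W(P)g\|_q\leq\|P\|_q\|g\|_q,
\end{equation}
with equality in the second formula when $P$ is a polynomial.

For $1\leq j\leq d$ we have
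$\Sigma_1\Sigma_{j-1}-\Sigma_j=\sum_aa\sum_{w}w$. The inner sum is over the
$O(K^{j-2})$ words of length $j-1$ that contain the letter $a$. So
$$
\|V_1V_{j-1}f-V_jf\|_p=O(K^{1-2/p})+o(1)=o(1).
$$
For $1\leq k\leq d$, write $\check\Sigma_1\Sigma_k=(K-k+1)\Sigma_{k-1}+J$.
By (ii), $|J|_q\leq(d+1)K^{(k+1)/q}$. With \eqref{eq:overlap} we get
$$
\|\check V_1W_kg-W_{k-1}g\|_q=O(K^{1/q-1/p})+o(1)=o(1).
$$
This also holds for $k=0$, since $|\check V_1|_q=K^{1/q-1/p}$. By
\eqref{eq:adjoint}, it follows that
$[V_jf,W_kg]=[V_{j-1}f,W_{k-1}g]+o(1)$ in $A_p(G)$. We iterate this and sum
over $j$ and $k$. For fixed polynomials $P,Q$ of degree at most $d$, we
obtain
\begin{equation}\label{eq:toeplitz}
[V(P)f,W(Q)g]=[f,W(\check PQ)g]+o(1).
\end{equation}

Take $\phi:=V(\Phi)$ and $\psi:=W(\Psi)$. The assertions on norms and
supports hold by (i), because $\Phi$ and $\Psi$ have no constant term. For
the same reason $W(\check\Phi)=0$. Up to terms $o(1)$, formula
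\eqref{eq:toeplitz} gives
\begin{gather*}
[\phi f,\psi g]-[f,g]=[f,W(\check\Phi\Psi-1)g],\qquad[\phi f,g]=0,\\
[f,\psi g]=[V(\Xi)f,W(\Theta)g]+[f,W(\Psi-\check\Xi\Theta)g].
\end{gather*}
We conclude by \eqref{eq:isom} and Theorem \ref{th:poly}.

\medskip\noindent\emph{Case (c).}
Choose $h$ whose conjugacy class is not relatively compact, and such that
$\|f-h^{-1}f\|_p\leq\e$ for all $f\in\FF$. Given $a_1,\dots,a_K\in G$ and
signs $\eta_n=\pm1$, put
$$
\theta:=(1-h)\sum_{n=1}^K\eta_na_n,\qquad
\phi:=(2K)^{-1/p}\theta,\qquad\psi:=(2K)^{-1/q}\theta .
$$
With $\sigma:=2-h-h^{-1}$, we have $\check\theta\theta=2K+\sum_nQ_n$, where
$$
Q_n:=-a_n^{-1}(h+h^{-1})a_n
+\eta_n\sum_{i<n}\eta_i\big(a_i^{-1}\sigma a_n+a_n^{-1}\sigma a_i\big).
$$
At step $n$ we can take $a_n^{-1}ha_n$, and hence also $a_n$, outside any
given compact set. So we can choose the $a_n$ successively, independently
of the signs, with three properties. The sets $C$, $Ca_n^{-1}$ and
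$C(ha_n)^{-1}$ are all disjoint. The functions $a_n^{-1}(1-h^{-1})g$ have
disjoint supports. The functions $Q_ng$ have disjoint supports.

The first property gives the assertions on norms and supports. It also
gives
$$
\|[f,\psi g]\|=\Big\|\Big[f-h^{-1}f,\,
(2K)^{-1/q}\sum_n\eta_na_ng\Big]\Big\|\leq\e .
$$
The second gives $\|[\phi f,g]\|\leq\|\check\phi g\|_q\leq2K^{1/q-1/p}$.
Finally, take the signs at random. The inequalities of Khintchine and
Minkowski give $\mathbb E\|Q_ng\|_q^q=O(K^{q/2})$. By the third property,
$$
\mathbb E\sum_{g\in\GG}\|(\check\phi\psi-1)g\|_q^q=O(K^{1-q/2})=o(1).
$$
So the first inequality of \eqref{eq:move} holds for large $K$ and some
choice of signs.
\end{proof}

\section{Positive and negative results in Eymard's problem}\label{sec:results}

We begin with systems of equations, which we solve by adding humps with
disjoint supports.

\begin{theorem}\label{th:system}
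Let $1<p<\infty$, $p\neq2$, let $G$ be noncompact and let $\e>0$. Let
$(u_{ij})$ be a finite or countable matrix with entries in $A_p(G)$, whose
rows and columns are absolutely summable. Then there exist
$f_i\in L^p(G)$ and $g_j\in L^q(G)$ such that $[f_i,g_j]=u_{ij}$ for all
$i,j$, and
$$
\|f_i\|_p^p\leq\sum_j\|u_{ij}\|+\e,\qquad
\|g_j\|_q^q\leq\sum_i\|u_{ij}\|+\e .
$$
When $G=\ZZ$, all $f_i$ and $g_j$ can be supported in $\NN$.
\end{theorem}

\begin{proof}
We first describe one correction. Let $\FF$, $\GG$ and $C$ be as in Theorem
\ref{th:move}, let $v\in A_p(G)$ and $\delta>0$. We claim that there are
compactly supported $f'$ and $g'$, vanishing on $C$, such that
\begin{equation}\label{eq:step}
\begin{gathered}
\|f'\|_p^p=\|g'\|_q^q\leq\|v\|,\qquad\|v-[f',g']\|\leq\delta,\\
\|[f',g]\|\leq\delta,\quad\|[f,g']\|\leq\delta\qquad(f\in\FF,\ g\in\GG).
\end{gathered}
\end{equation}
Approximate $v$ within $\delta/2$ by a finite sum $\sum_r[f^r,g^r]$ of
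coefficients of compactly supported functions, with
$\sum_r\|f^r\|_p\|g^r\|_q\leq\|v\|$. Normalize so that
$\|f^r\|_p^p=\|g^r\|_q^q$. Choose $\phi_r,\psi_r$ successively by Theorem
\ref{th:move}. At step $r$, enlarge $C$ and add to $\FF$ and $\GG$ the
functions $f^r,g^r$ and all $\phi_sf^s,\psi_sg^s$ with $s<r$. If the
tolerances are small enough, then $f':=\sum\phi_rf^r$ and
$g':=\sum\psi_rg^r$ satisfy \eqref{eq:step}.

Now list the pairs $(i,j)$ so that each of them appears infinitely often,
and start with all $f_i$ and $g_j$ equal to $0$. At any stage only finitely
many of them will be nonzero, and they will have compact supports. Call
$e_{ij}:=u_{ij}-[f_i,g_j]$ the current errors.

At step $n\geq1$, let $(i,j)$ be the $n$-th pair of the list. Apply
\eqref{eq:step} to $v=e_{ij}$ and the current functions, and replace
$f_i,g_j$ by $f_i+f',g_j+g'$. The new value of $e_{ij}$ has norm at most
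$3\delta$. Only finitely many other errors change, each by at most
$\delta$. We take $\delta$ so small that the norms of the new $e_{ij}$ and
of all these changes add up to at most $2^{-n}\e$.

Fix $i$. A step in row $i$ lowers $\sum_j\|e_{ij}\|$ by at least
$\|v\|-2^{-n}\e$. Any other step raises it by at most $2^{-n}\e$. So the
norms $\|v\|$ of the steps in row $i$ add up to at most
$\sum_j\|u_{ij}\|+\e$. The corrections have disjoint supports. Hence $f_i$
converges in $L^p$ and its limit satisfies the stated bound. The same
argument applies to $g_j$. If $(i,j)$ is treated at step $n$, then
$\|e_{ij}\|\leq2^{1-n}\e$ at all later stages. So all errors tend to $0$.

The assertion for $\ZZ$ follows from the one in Theorem \ref{th:move}.
\end{proof}

The next two theorems answer the problems of the introduction.

\begin{theorem}\label{th:eymard}
Let $1<p<\infty$, $p\neq2$, and let $G$ be a locally compact group.
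\begin{itemize}
\item[(i)] If $G$ is finite or noncompact, every $u\in A_p(G)$ is a single
coefficient $[f,g]$. In the noncompact case, $\|u\|$ is the infimum of
$\|f\|_p\|g\|_q$ over such representations.
\item[(ii)] If $G$ is infinite and compact, some $u\in A_p(G)$ is not even
a finite sum of coefficients.
\end{itemize}
\end{theorem}

\begin{proof}
For finite $G$, take for $f$ a point mass at the identity. For noncompact
$G$, apply Theorem \ref{th:system} to a matrix with one entry.

Let us prove (ii). Normalize the Haar measure, and put
$\hat f(\pi):=\int f(y)\pi(y)^*dy$ for an irreducible representation $\pi$
of dimension $d_\pi$. For a finite set $E$ of such representations, let
$P_E$ be the corresponding partial sum of the Fourier series. The norms
$\|P_E\|_{p\to2}$ are unbounded, because $G$ has open sets of arbitrarily
small measure. They remain unbounded if $E$ has to avoid a given finite
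set.

So we can choose inductively disjoint finite sets $E_k$ and numbers
$1=t_1<t_2<\cdots$ such that, with $P_k:=P_{E_k}$,
$$
\beta_k:=\|P_k\|_{p\to2}\geq2^kt_k,\qquad
\|P_k\|_{1\to2}\,t_{k+1}^{1-p}\leq2^{-k}.
$$
If $\|f\|_p\leq1$, we cut $f$ at the levels $t_k$ and $t_{k+1}$ and find
$$
\beta_k^{-1}\|P_kf\|_2\leq2^{1-k}
+\|f\,\mathbf 1_{\{t_k<|f|\leq t_{k+1}\}}\|_p .
$$
Thus $(\beta_k^{-1}\|P_kf\|_2)_k\in\ell^p$ for every $f\in L^p$. Also
$(\|P_kg\|_2)_k\in\ell^2$ for every $g\in L^q\subset L^2$.

Let $\|\cdot\|_{S_1}$ and $\|\cdot\|_{S_2}$ be the trace and
Hilbert--Schmidt norms. Consider the continuous seminorms
$$
\sigma_k(u):=\beta_k^{-1}\sum_{\pi\in E_k}d_\pi
\Big\|\int_Gu(x)\pi(x)\,dx\Big\|_{S_1}
$$
on $A_p(G)$. For $u=[f,g]$ the integral equals $\hat g(\pi)^*\hat f(\pi)$,
so that $\sigma_k(u)\leq\beta_k^{-1}\|P_kf\|_2\|P_kg\|_2$. Define $t$ by
$1/t=1/p+1/2$, and note that $t<1$. By H\"older's inequality,
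\begin{equation}\label{eq:obstruction}
(\sigma_k(u))_k\in\ell^t
\quad\text{whenever $u$ is a finite sum of coefficients.}
\end{equation}

Now take $f_k$ with $\|f_k\|_p=1$ and $\|P_kf_k\|_2\geq\beta_k/2$. Define
$g_k$ by
$$
\hat g_k(\pi):=\hat f_k(\pi)U_\pi/\|P_kf_k\|_2\quad(\pi\in E_k),\qquad
\hat g_k(\pi):=0\quad(\pi\notin E_k),
$$
where the $U_\pi$ are unitary matrices. Fig\`a-Talamanca and Rider
\cite{FR} proved that, for independent Haar distributed $U_\pi$ and
arbitrary matrices $A_\pi$,
$$
\mathbb E\Big|\sum d_\pi\operatorname{tr}(A_\pi U_\pi)\Big|^q
\leq C_q\Big(\sum d_\pi\|A_\pi\|_{S_2}^2\Big)^{q/2}.
$$
Applying this at each point of $G$, we find $U_\pi$ for which
$\|g_k\|_q^q\leq C_q$. We have $\sigma_k([f_k,g_k])\geq1/2$, and
$\sigma_k([f_l,g_l])=0$ for $l\neq k$. The function
$$
u:=\sum_{k\geq2}\frac{[f_k,g_k]}{k\log^2k}
$$
belongs to $A_p(G)$ and violates \eqref{eq:obstruction}.
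\end{proof}

\begin{theorem}\label{th:index}
Let $1<p<\infty$, $p\neq2$. For every $n\in\{1,2,\dots,\infty\}$, the shift
on $\ell^p(\NN)$ has a closed invariant subspace of index $n$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{th:system} on $\ZZ$ to the diagonal matrix of size $n$
whose diagonal entries are $\delta_0$. We get $f_i\in\ell^p(\NN)$ and
$g_j\in\ell^q(\NN)$ such that $\langle z^kf_i,g_j\rangle=[f_i,g_j](k)$
equals $1$ when $k=0$ and $i=j$, and $0$ otherwise. Let $M$ be the closed
span of the $z^kf_i$ with $k\geq0$. Each $g_j$ annihilates $zM$, so the
$f_i$ are linearly independent modulo $zM$. When $n$ is finite they also
span $M$ modulo $zM$, because $zM$ is closed.
\end{proof}

\begin{remark}
Theorem \ref{th:poly} also shows that Nehari's theorem does not extend to
$\ell^p$, $p\neq2$, a question raised in \cite{BS}. Let $1<p<2$, and let
$c\in\ell^p$ be supported by the powers of $4$. The part $j\geq k$ of the
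Hankel matrix $(c_{j+k})_{j,k\geq0}$ has at most one nonzero entry in each
row. So its norms on $\ell^p$ and $\ell^q$ are at most $\|c\|_p$. By
transposition, the whole matrix is bounded on both spaces.

Suppose that $c$ is the restriction to $\NN$ of the kernel of a convolution
operator $T$ bounded on $\ell^p(\ZZ)$. Writing
$\Psi=\check\Xi\Theta+(\Psi-\check\Xi\Theta)$, we get
$|\sum c_n\Psi_n|\leq2\e\|T\|$ for the polynomial $\Psi$ of Theorem
\ref{th:poly}. Since $\|\Psi\|_q=1$ and $\e$ is arbitrary, the uniform
boundedness principle shows that some $c$ has no such extension. The same
$c$ serves for the exponent $q$.
\end{remark}

\end{document}
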